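# Near-optimal lower bounds for certifying pure states with adaptive single-qubit measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gupta, He and O'Donnell showed that every $n$-qubit pure state can be certified from $O(n/\varepsilon)$ copies by adaptive single-qubit measurements, with tolerance of order $1/n$. They asked whether either dependence on $n$ is necessary. We show that both are, up to factors $n^{o(1)}$. Some targets need $n^{1-o(1)}/\varepsilon$ copies, and tolerance $n^{-1+\Omega(1)}$ costs superpolynomially many copies. Distinguishing fidelity at least $0.99$ from fidelity at most $0.01$ can require $\exp(n^{1/2-o(1)})$ copies. The hard instances use an idea from phase retrieval: a slowly varying phase is nearly invisible when the measurement graph has a small spectral gap.

## 1. Introduction

We are given a description of a pure state $\psi$ on $n$ qubits and copies of an unknown state $\rho$. The task is to decide whether the fidelity $F(\rho)=\langle\psi|\rho|\psi\rangle$ is large or small.

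A *strategy* measures the qubits of one copy one at a time, each once, with arbitrary finite-outcome single-qubit POVMs. Both the next qubit and its POVM may depend on earlier outcomes. Let $d(\rho,\rho')$ be the supremum, over strategies, of the total variation distance between the outcome laws for $\rho$ and $\rho'$.

A *tester* makes such measurements on many copies. It may randomize, interleave the copies, and use unlimited classical computation. It must be correct with probability at least $2/3$.

### Previous results

Huang, Preskill and Soleimanifar [2] certified almost all targets from polynomially many copies. Gupta, He and O'Donnell [3] handled every target: $O(n/\varepsilon)$ copies distinguish $F\ge1-\varepsilon/(2n)$ from $F\le1-\varepsilon$. They asked two questions.

1. Is the factor $n$ in the number of copies necessary?
2. Can the tolerance $1/n$ be improved, or even made constant?

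Coladangelo, Li, Slote and Wu [4] also pose robust certification of all states as an open problem. For Haar-typical targets, constant tolerance is achievable with a number of copies independent of $n$; see [5] and the concurrent work of Du et al. discussed there.

The known lower bounds restrict the tester further.

- Exponential bounds hold for testers with limited adaptivity [3], and for adaptive testers confined to the $X,Y,Z$ bases [6].
- Tests that decide using only the last few qubits have poor robustness [4].
- Cao and Bai [7] determine the polynomial copy complexity of typical targets when there is no feedback within a copy.

For the full model of [3], I know of no earlier lower bound that grows with $n$.

### New results

**Theorem 1.** For every $\gamma\in(0,1)$ and all sufficiently large $n$, there is an $n$-qubit pure state $\psi$ with the following properties.

**(a)** Some state $\rho$ has $F(\rho)\le1/100$ and $d(\psi,\rho)\le n^{-1+\gamma}$.

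**(b)** For every $\eta\in[n^{-1+\gamma},1]$ there are states $\rho_\pm$ with
$$F(\rho_+)\ge1-\eta,\qquad F(\rho_-)\le1/100,\qquad d(\rho_+,\rho_-)\le\exp\big(-\sqrt{\eta n^{1-\gamma}}\big).$$

**Corollary 2.** For this target, $\eta$ as above, and $0<\varepsilon\le1/2$, every tester needs at least the following number of copies.

| Task | Copies |
|---|---|
| $F=1$ versus $F\le1-\varepsilon$ | $n^{1-\gamma}/(6\varepsilon)$ |
| $F\ge1-2\eta\varepsilon$ versus $F\le1-\varepsilon$ | $\exp(\sqrt{\eta n^{1-\gamma}})/(6\varepsilon)$ |
| $F\ge0.99$ versus $F\le0.01$ | $\exp(n^{(1-\gamma)/2}/10)/3$ |

*Proof.* Replace the copies one at a time. At each replacement the other copies can be simulated classically, so the tester acts on the replaced copy as a randomized strategy. Distinguishing two states therefore needs at least $1/(3d)$ copies. This gives the last row. For the first two rows, replace each state $\rho$ in Theorem 1 by $(1-2\varepsilon)|\psi\rangle\langle\psi|+2\varepsilon\rho$. This multiplies $d$ by $2\varepsilon$. ∎

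Both questions of [3] are thus settled up to $n^{o(1)}$ factors. The last row also rules out fidelity estimation for all targets from polynomially many copies. The target is obtained probabilistically, and I do not claim that the exponent $1/2$ is optimal.

### The idea

Cheng, Daubechies, Dym and Lu [1] glue local phase information along a signal-dependent weighted graph. Its algebraic connectivity controls stability, and a slowly varying phase shows that this dependence is sharp [1, Theorem 2.9 and Proposition 3.3]. Spectral gaps also appear in the upper bounds of [2].

Our target is a superposition of branches labelled by a discretized Gaussian vector $z\in\mathbb R^m$, where $m$ is nearly $n$. Measuring $o(n)$ qubits gives a transcript $x$. This defines a graph on the branches with edge weights
$$\sum_x P(z,x)P(z',x)/P(x).$$
Here the tester chooses the graph. We construct a state for which *every* strategy puts almost all the weight on edges of length far below the typical distance $\sqrt m$. A random slowly varying phase then destroys the fidelity while barely changing the statistics. Matching moments of the strength of this phase gives part (b).

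## 2. An ensemble that every strategy localizes

Fix an integer $S\ge37$, and let the integer $K$ tend to infinity. The constants $C,c>0$ depend only on $S$ and may change from line to line. We write $A\lesssim B$ for $A\le C(\log K)^CB$. Unmarked vector norms are Euclidean. Set
$$m=K^S,\quad n=K^{S+138},\quad D=K^{12},\quad N=nD,\quad \delta=D^{-6},\quad r=D^3,\quad k=\lfloor m/\log^2m\rfloor,$$
$$\omega_s^2=K^{s-6},\qquad \kappa_s=K^{s-1/2},\qquad d_s=50^s,\qquad t_s=\lfloor nK^{-1/(4d_s)}\rfloor\ \ (s\ge1),\qquad t_0=0.$$
Then $t_1<\dots<t_S=o(n)$, and
$$\delta^2N=mK^6,\qquad \delta^2n=mK^{-6},\qquad n/D^4=mK^{90}.\tag{1}$$

### The random design

For each *stage* $s=1,\dots,S$, draw $N$ independent uniform $d_s$-subsets of the qubits, called *edges*. Each edge carries $3^{d_s}$ *terms*, one for each labelling of its qubits by the three Pauli axes. Write $\sigma_e$ for the Pauli string of a term $e$, and $\omega_e=\omega_s$ if $e$ has stage $s$. In set operations, a term stands for its support.

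For each term, independently draw $u_e\sim\mathcal N(0,I_m/m)$ and a uniform phase $b_e$. Define
$$w_e(z)=\delta\cos(\omega_e\,u_e\cdot z+b_e),\qquad z\in\mathbb R^m.$$
Later stages resolve finer scales of $z$. Their edges are larger, which prevents a strategy from completing many of them early.

**Lemma 3.** For large $K$ there is a realization with the following properties.

- **(A)** Each qubit lies in at most $CD$ terms. Each pair of qubits lies in at most $C$ terms.
- **(B)** If $|T|\le t_s$, at most $Cn$ terms of stage greater than $s$ have at most one qubit outside $T$.
- **(C)** If $a$ has at most $2k$ nonzero entries, then $\frac12|a|\le|\sum_ea_eu_e|\le2|a|$.
- **(D)** Let $|T|=t_s$ and $|z|\le m$, and let $\Pi$ be an orthogonal projection of rank $r$. At least $cNK^{-1/4}$ stage-$s$ edges inside $T$ satisfy $|\Pi\nabla w_e(z)|^2\ge\delta^2\omega_s^2r/(8m)$ for all their terms.
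- **(E)** For every such $\Pi$, the sum of $|\Pi u_e\cdot\Pi u_f|$ over distinct intersecting terms $e,f$ is at most $CND\sqrt r/m$.

*Proof.* We show that each property holds with probability $1-o(1)$.

The degree bound in (A) follows from Chernoff's inequality. A fixed pair lies in five edges with probability $O((D/n)^5)=o(n^{-2})$.

For (B), a given edge qualifies with probability at most $C(t_s/n)^{d_{s+1}-1}\le C/D$. Apply Chernoff's inequality and a union bound over the $2^n$ sets $T$.

Property (C) is the restricted isometry property of Gaussian matrices [8], which holds because $k\log N=o(m)$.

For (D) and (E), take a net of pairs $(z,\Pi)$ with mesh $m^{-C}$ and size $\exp(Cmr\log m)$. Since $|u_e|\le2$, it suffices to prove slightly stronger bounds on the net.

Fix $T,z,\Pi$. The phase $\omega_eu_e\cdot z+b_e$ is uniform and independent of $u_e$. So with probability at least $cK^{-1/4}$, an edge lies in $T$ and all its terms satisfy the bound in (D) with $4$ in place of $8$. Edges are independent. The failure probability is therefore $\exp(-cNK^{-1/4})$, and $NK^{-1/4}\gg n+mr\log m$.

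For (E), use (A) to split the intersecting pairs into $CD$ classes such that no term appears twice in a class. Within a class, the variables $m|\Pi u_e\cdot\Pi u_f|/\sqrt r$ are independent with bounded subexponential norm. By Bernstein's inequality their sum is at most $CN$, except with probability $e^{-N}$. Take a union bound. ∎

Fix such a realization. Property (C) has the following consequence.

**Flatness.** Any $2k$ entries of $(u_e\cdot v)_e$ have norm at most $2|v|$. Hence all but the $k$ largest entries have modulus at most $2|v|/\sqrt k$.

### The mixed states

A *matching* $\mathcal M$ is a set of pairwise disjoint terms. For a weight vector $w$, put
$$\rho(w)=2^{-n}\sum_{\mathcal M}\prod_{e\in\mathcal M}w_e\sigma_e .$$
Given vectors $x_i\in\mathbb R^3$ with $|x_i|\le3$, let $\chi_e$ be the product over $i\in e$ of the coordinate of $x_i$ that $e$ selects. Define
$$Z_T(w)=\sum_{\mathcal M\text{ inside }T}\ \prod_{e\in\mathcal M}w_e\chi_e .$$
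For $i\in T$ we have the usual matching-polynomial recursion (compare [9]):
$$Z_T=Z_{T\setminus i}+\sum_{e:\ i\in e\subseteq T}w_e\chi_eZ_{T\setminus e}.\tag{2}$$

For complex $w$ with $|w|_\infty\le c/D$, induction on $|T|$ gives $Z_T\ne0$ and
$$|Z_T/Z_{T\setminus i}-1|\le CD|w|_\infty\le\tfrac12.\tag{3}$$
Indeed, the sum in (2) has at most $CD$ terms, and inductively $|Z_{T\setminus e}/Z_{T\setminus i}|\le2^{d_S}$.

Call $w$ *small* if $|w|_\infty\le10\delta$. For small $w$,
$$\big|\log|Z_T|\big|\le Cn/D^5,\qquad |\partial_e\log Z_T|\le C,\qquad \sum_f|\partial_f\partial_e\log Z_T|\le CD.\tag{4}$$
The first bound follows from (3). The second holds on the whole polydisc of radius $c/D$, since $\partial_e\log Z_T=\chi_eZ_{T\setminus e}/Z_T$ for $e\subseteq T$. The third follows from the second by Cauchy's estimate.

Let $\xi_i$ be independent uniform unit vectors, and evaluate $Z_{[n]}$ at $x_i=3\xi_i$. Then
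$$\rho(w)=\mathbb E\Big[Z_{[n]}(w)\bigotimes_i\frac{I+\xi_i\cdot\sigma}{2}\Big].$$
So for small real $w$, the matrix $\rho(w)$ is a state and
$$\rho(w)\preceq2^{-n+o(n)}I.\tag{5}$$

Sections 3–6 prove the following.

**Proposition 4 (forced localization).** Draw $z\sim\mathcal N(0,I_m)$ and apply any strategy to $\rho(w(z))$. For each $1\le s\le S-36$ there is an estimator $\hat z$, depending only on the first $t_s$ outcomes, such that
$$P\big(|z-\hat z|^2>CmK^{1/2-s}\big)\le C\exp(-cK^{S-s}).$$

## 3. Transcripts

Fix a strategy. By refining its POVMs, we may assume that at step $t$ it measures a qubit $i_t$ with rank-one effects $\nu_t(x)(I+x\cdot\sigma)$. Here $\nu_t$ is a probability distribution on unit vectors with mean zero. Both $i_t$ and $\nu_t$ are *predictable*, meaning that they are determined by earlier outcomes.

Write $x_t$ for the outcome and $T_t=\{i_1,\dots,i_t\}$. Let $Q$ be the law of the transcript for the maximally mixed state. Under $Q$, each $x_t$ has conditional mean zero. For the state $\rho(w)$, the first $t$ outcomes have density $Z_{T_t}(w)$ with respect to $Q$.

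Let $E_t$ be the set of terms completed at step $t$. Define predictable vectors $\ell_t(h),a_t(w)\in\mathbb C^3$ by the following identities of linear forms in $x_t$:
$$x_t\cdot\ell_t(h)=\sum_{e\in E_t}h_e\chi_e,\qquad 1+x_t\cdot a_t(w)=Z_{T_t}(w)/Z_{T_{t-1}}(w).$$
By (2) and (3), $|a_t(w)-\ell_t(w)|\le CD^2|w|_\infty^2$. For small $w$, Cauchy's estimate gives
$$|\partial a_t(w)[h]-\ell_t(h)|\le|h|_\infty,\qquad |\partial^2a_t(w)[h,h]|\le CD^2|h|_\infty^2.\tag{6}$$

Define
$$\|h\|_s^2=N\max_{\mathrm{stage}(e)\le s}|h_e|^2+n|h|_\infty^2 .$$

**Lemma 5.** Fix a deterministic complex vector $h$.

**(i)** We have $\sum_{t\le t_s}|\ell_t(h)|^2\le C\|h\|_s^2$, except with probability $\exp(-cn/D^4)$. This holds under $Q$, and under the transcript law of $\rho(w)$ for any small real $w$.

**(ii)** If $w$ is real and both $w$ and $w+h$ are small, then, with $Z=Z_{T_{t_s}}$,
$$\mathbb E_Q\big[|Z(w+h)|^2/Z(w)\big]\le2\exp(C\|h\|_s^2).$$

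*Proof.* (i) For a qubit $i$, consider the terms $e\ni i$ whose other qubits are all measured by time $t$ and before $i$. Their sum $\sum h_e\chi_e$ is a linear form in the outcome of qubit $i$. Let $g_i(t)\in\mathbb C^3$ be its coefficient vector. Then $g_i$ is a $Q$-martingale starting at zero, and $\ell_t(h)=g_{i_t}(t_s)$. Hence
$$\sum_{t\le t_s}|\ell_t(h)|^2\le\sum_i|g_i(t_s)|^2=\sum_{t,i}|\Delta g_i(t)|^2+2\operatorname{Re}\sum_{t,i}\langle g_i(t-1),\Delta g_i(t)\rangle .$$

By (A), each increment $\Delta g_i(t)$ involves at most $C$ terms. Each term contributes at most once, and only if at most one of its qubits lies outside $T_{t_s}$. By (B), the first sum is at most $C\|h\|_s^2$.

At each step at most $CD$ of the $g_i$ change, and $|g_i|\le CD|h|_\infty$. So the second sum is a martingale with increments at most $CD^2|h|_\infty^2$. By Azuma's inequality, it exceeds $n|h|_\infty^2$ with probability at most $\exp(-cn/D^4)$. The first bound in (4) transfers this estimate to $\rho(w)$.

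(ii) Let $\Delta_t=a_t(w+h)-a_t(w)$. Since $x_t$ has conditional mean zero,
$$\mathbb E_Q\Big[\frac{|1+x_t\cdot a_t(w+h)|^2}{1+x_t\cdot a_t(w)}\ \Big|\ \text{past}\Big]\le1+2|\Delta_t|^2 .$$
Therefore $\exp(-2\sum_t|\Delta_t|^2)\,|Z(w+h)|^2/Z(w)$ has mean at most one. On the event in (i), (6) gives $\sum_t|\Delta_t|^2\le C\|h\|_s^2$. By (4), the complementary event contributes at most $\exp(Cn/D^5-cn/D^4)\le1$. ∎

Let $A_s(z)$ be the $t_s\times m$ matrix whose row $t$ is
$$\sum_{e\in E_t,\ \mathrm{stage}(e)=s}\chi_e\nabla w_e(z).$$
It describes the information about $z$ supplied by stage $s$. A strategy can suppress this information in only a few directions.

**Lemma 6.** For every transcript and every $|z|\le m$, the matrix $A_s(z)^TA_s(z)$ has fewer than $r$ eigenvalues below $\kappa_s$.

*Proof.* Let $\Pi$ be any projection of rank $r$, and expand the squared norms of the rows of $A_s(z)\Pi$. The sum of $\chi_e^2$ over the terms of a completed edge is one, and the terms in one row intersect. So (D) and (E) give
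$$\|A_s(z)\Pi\|_F^2\ge\frac{\delta^2\omega_s^2N}{m}\big(cK^{-1/4}r-CD\sqrt r\big)=rK^s\big(cK^{-1/4}-CK^{-6}\big)>r\kappa_s.\qquad∎$$

## 4. Removing the fine stages

Let $w^{(j)}$ be $w$ with all stages above $j$ set to zero. Let $P_j$ be the joint law of $z\sim\mathcal N(0,I_m)$ and the transcript of $\rho(w^{(j)}(z))$. Thus $P=P_S$.

**Lemma 7.** Let $s\ge1$ and $s+6\le j\le S$. Put $y=z+K^{-s/2}g$, where $g$ is an independent standard Gaussian vector. Every event $B$ determined by $y$ and the first $t_s$ outcomes satisfies
$$P_j(B)\le2P_{s+6}(B)^{1/2}.$$

*Proof.* Call stages up to $s+6$ *coarse* and the others *fine*. Write $w^c=w^{(s+6)}$, $w^f=w^{(j)}-w^c$, $T=T_{t_s}$ and $p=P_{s+6}(B)$. In the expectations below, the transcript has law $Q$ and is independent of $(z,y)$. Consider the polynomial
$$G(\lambda)=\mathbb E\big[1_BZ_T(w^c(z)+\lambda w^f(z))\big]=\sum_lG_l\lambda^l .$$
We have $G_0=p$ and $G(1)=P_j(B)$.

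For any $h(z)$ such that $w^c(z)+h(z)$ is small, Cauchy–Schwarz and Lemma 5(ii) give
$$\mathbb E\big[1_B|Z_T(w^c(z)+h(z))|\big]\le\sqrt{2p}\,\exp\big(C\sup_z\|h(z)\|_s^2\big).\tag{7}$$

*High degrees.* On $|\lambda|=2$, (7) gives $|G(\lambda)|\le\sqrt{2p}\,e^{C\delta^2n}$. Since $\delta^2n=o(k)$, Cauchy's estimate yields $\sum_{l>k}|G_l|=o(1)\sqrt p$.

*Degrees $1\le l\le k$.* Expand the fine cosines into exponentials. Then $G_l$ is a sum of at most $(CN)^l$ expressions of the form
$$\mathbb E\big[1_B\,1_{\mathcal M\text{ inside }T}\ \theta\ Z_{T\setminus\mathcal M}(w^c(z))\,e^{i\xi\cdot z}\big].\tag{8}$$
Here $\mathcal M$ is a fixed matching of $l$ fine terms, $\xi=\sum_{e\in\mathcal M}\pm\omega_eu_e$, and $\theta$ depends only on the transcript and has $|\theta|\le1$.

We claim that some $\beta_0\in\mathbb R^m$ satisfies
$$|\beta_0|\le1,\qquad |u_e\cdot\beta_0|\le2/\sqrt k\ \text{ for all coarse }e,\qquad \xi\cdot\beta_0\ge\tfrac12\sqrt{lK^{s+1}}.$$
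By convex duality, the maximum of $\xi\cdot\beta_0$ under the first two constraints is
$$\inf_a\Big\{\Big|\xi-\sum_{e\text{ coarse}}a_eu_e\Big|+2|a|_1/\sqrt k\Big\}.$$
As in compressed sensing [8], sort the entries of $a$ by decreasing modulus into blocks of size $k$. The norms of all blocks after the first sum to at most $|a|_1/\sqrt k$. By (C), these blocks contribute a vector of norm at most $2|a|_1/\sqrt k$. Now apply (C) to the first block together with $\mathcal M$, and use $\omega_e^2\ge K^{s+1}$ on $\mathcal M$. This proves the claim.

Put $\beta=\sqrt l\,K^{-s/2-1/4}\beta_0$. Given $y$, the vector $z$ is Gaussian with covariance $(1+K^s)^{-1}I$. The integrand in (8) is a trigonometric polynomial in $z$, so we may shift the contour from $z$ to $z+i\beta$. This multiplies the modulus of $e^{i\xi\cdot z}$ times the Gaussian density by
$$\exp\big(-\xi\cdot\beta+(1+K^s)|\beta|^2/2\big)\le\exp(l-lK^{1/4}/2).$$

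For coarse $e$ we have $\omega_e|u_e\cdot\beta|\le2K^{-1/4}$. So $h(z)=w^c(z+i\beta)-w^c(z)$ satisfies $|h_e|\le2\delta\omega_e|u_e\cdot\beta|$. By (1),
$$\|h\|_s^2\le C\delta^2(N\omega_s^2+nK^s)\,\frac lk\,K^{-s-1/2}\le l .$$
Also $|Z_{T\setminus\mathcal M}|\le C^l|Z_T|$ by (3). Thus (7) bounds the modulus of (8) by $\sqrt p\,\exp(Cl-lK^{1/4}/2)$.

Since $\log N=O(\log K)$, summing gives $\sum_{l=1}^k|G_l|=o(1)\sqrt p$. Hence $G(1)\le p+o(1)\sqrt p\le2\sqrt p$. ∎

## 5. Curvature of the posterior

Fix $1\le s\le S-6$ and work under $P_{s+6}$. Let $e^{-V}$ be the conditional density of $z$ given the first $t_s$ outcomes. Thus
$$e^{-V(z')}=\varphi(z')\,Z(w^{(s+6)}(z'))/\bar Z,$$
where $\varphi\le1$ is the standard Gaussian density, $Z=Z_{T_{t_s}}$, and $\bar Z$ is the marginal density of the transcript with respect to $Q$. Put $R_j^2=m\log K/\kappa_{j-1}$.

**Lemma 8.** With probability at least $1-Ce^{-m}$, the following holds at every $z'$ with $|z'-z|\le2R_s$. For $j\in\{s-1,s\}$ with $j\ge1$, and every $z^\circ$ with $|z^\circ|\le m$ and $|z'-z^\circ|\le R_j$,
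$$\nabla^2V(z')\succeq\tfrac15A_j(z^\circ)^TA_j(z^\circ)-\tfrac1{30}\kappa_jI.\tag{9}$$
If $s=1$, then also $\nabla^2V(z')\succeq\kappa_0I$.

*Proof.* **Step 1: fixed points and a fixed direction.** Fix $z'$, $z^\circ$ with $|z'-z^\circ|\le2R_j$, and a unit vector $v$. In this step we use the transcript law $P^{z'}$ of $\rho(w^{(s+6)}(z'))$. All terms present have $\omega_e^2\le K^s$.

Regard $\log Z$ as a function of the numbers $u_e\cdot z'$, treated as independent variables. By (4), its Hessian is a diagonal matrix of norm $O(\delta K^s)$ plus a matrix of norm $O(D\delta^2K^s)$.

Let $\alpha=(u_e\cdot v)_e$, and let $\alpha^\flat$ be $\alpha$ with its $k$ largest entries set to zero. Flatness gives
$$|\alpha-\alpha^\flat|\le2,\qquad |\alpha^\flat|_\infty\lesssim m^{-1/2},\qquad |\alpha^\flat|\lesssim\sqrt{N/m}=K^3/\delta .$$
The vectors $\alpha^\flat$ and $\alpha-\alpha^\flat$ have disjoint supports. So replacing the direction $\alpha$ by $\alpha^\flat$ changes the second derivative by $\lesssim\delta K^s+D\delta K^{s+3}=o(K^{s-2})$.

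Let dots denote derivatives in the direction $\alpha^\flat$. Then
$$\nabla^2V(z')[v,v]=1+J-M+o(K^{s-2}),$$
where
$$J=\sum_{t\le t_s}\Big(\frac{x_t\cdot\dot a_t}{1+x_t\cdot a_t}\Big)^2,\qquad M=\sum_{t\le t_s}\frac{x_t\cdot\ddot a_t}{1+x_t\cdot a_t}.$$

We have $|\dot w_e|\lesssim\delta\omega_e/\sqrt m$ and $|\ddot w_e|\lesssim\delta\omega_e^2/m$. Outside the exceptional events of Lemma 5(i), equations (1) and (6) give
$$\sum_t|\dot a_t|^2\lesssim\frac{\delta^2(N\omega_s^2+nK^s)}m\lesssim K^s,\qquad \sum_t|\ddot a_t|^2\lesssim\frac{\delta^2(N\omega_s^4+nK^{2s})}{m^2}\lesssim\frac{K^{2s-6}}m .$$
In particular $J\lesssim K^s$.

Under $P^{z'}$, the outcome $x_t$ has conditional law $(1+x\cdot a_t)\nu_t(x)$. So $M$ is a martingale whose increments are bounded by the predictable quantities $2|\ddot a_t|$. By Azuma's inequality, the probability that the last display holds and $|M|>K^{s-7/4}$ is at most $\exp(-mK^{9/4})$.

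To bound $J$ from below, keep only the steps $t\le t_j$. We compare the vector $(x_t\cdot\dot a_t)_{t\le t_j}$ with $A_j(z^\circ)v$. Their difference has four parts.

- Replacing $\dot a_t$ by $\ell_t(\dot w)$ contributes squared norm at most $n|\dot w|_\infty^2\lesssim K^{s-6}$.
- Removing all stages other than $j$ contributes $\lesssim K^{j-1}+K^{s-6}$, by Lemma 5(i) at time $t_j$.
- In stage $j$, set $h_e=\dot w_e-\partial_vw_e(z^\circ)$. Set aside the $k$ terms with largest $|u_e\cdot v|$ and the $k$ terms with largest $|u_e\cdot(z'-z^\circ)|$. On the other terms, $|h_e|\lesssim\delta\omega_j^2R_j/m$. By Lemma 5(i), they contribute $\lesssim K^{j-9/2}$.
- On the terms set aside, $h$ has norm at most $C\delta\omega_j$ by flatness. Since $|E_t|\le CD$, they contribute at most $CD\delta^2\omega_j^2$.

Each contribution is $o(\kappa_j)$. Since $1+x_t\cdot a_t\le3/2$, we obtain
$$J\ge\tfrac29|A_j(z^\circ)v|^2-o(\kappa_j).$$
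Note also that $K^{s-7/4}=o(\kappa_{s-1})$. Thus, except with $P^{z'}$-probability $e^{-4mK^2}$,
$$\tfrac29|A_j(z^\circ)v|^2+1-o(\kappa_j)\ \le\ \nabla^2V(z')[v,v]\ \le\ \tfrac12K^{s+1/4}.\tag{10}$$
When $s=1$, using only $J\ge0$ also gives the lower bound $1-o(1)$.

**Step 2: all points of moderate posterior density.** If $V(z')\le2mK^2$, then $\bar Z\le e^{2mK^2}Z(w^{(s+6)}(z'))$. So the $P_{s+6}$-probability that $V(z')\le2mK^2$ and Step 1 fails is at most $e^{-2mK^2}$.

By (3) and Cauchy's estimate, $V$, $\nabla^2V$ and $A_j$ are $m^C$-Lipschitz on the ball of radius $m$. Take a union bound over a net of triples $(z',z^\circ,v)$ of size $e^{Cm\log m}$. Except with probability $e^{-m}$, the conclusions of the lemma and the bound
$$\nabla^2V(z')\preceq K^{s+1/4}I\tag{11}$$
then hold at every $z'$ with $|z'|\le m$ and $V(z')\le mK^2$.

**Step 3: a ball around the true point.** Except with probability $Ce^{-m}$, three further bounds hold.

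- We have $|z|\le m/2$.
- We have $V(z)\le Cm\log m$. Indeed, the posterior mass of $\{V>b\}$ in the ball of radius $m$ is at most $e^{-b}(2m)^m$.
- We have $V\ge-Cm\log m$ throughout that ball. Indeed, $\mathbb E\,e^{-V(z')}\le1$ for each fixed $z'$, so Markov's inequality applies on a net.

Let $R\le2R_s$ be maximal such that $V\le mK^2$ on the ball of radius $R$ about $z$. For $|h|\le R$, (11) gives
$$V(z+h)\le2V(z)-V(z-h)+K^{s+1/4}|h|^2\lesssim mK^{7/4}.$$
This is less than $mK^2$, so continuity forces $R=2R_s$. Step 2 therefore applies on the whole ball. ∎

## 6. Gluing the scales

We use two standard facts [10]. Suppose a density $e^{-U}$ on a convex set has $\nabla^2U\succeq\kappa I$. Then its covariance is at most $\kappa^{-1}I$, by the Brascamp–Lieb inequality. Also, a $1$-Lipschitz function exceeds its mean by $b$ with probability at most $e^{-\kappa b^2/2}$.

The next proof adds an auxiliary Gaussian observation, a device familiar from stochastic localization [11].

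**Lemma 9.** Let $z$ have density proportional to $e^{-V}$ on a compact convex set $\Omega$. Suppose $\nabla^2V+\kappa\Pi\succeq(\kappa/6)I$ on $\Omega$, where $\Pi$ is a projection of rank at most $L$. For every $z_0\in\mathbb R^m$ there is $z_1\in\Omega$ such that, for each projection $\Pi'$, with probability at least $1-2e^{-L}$,
$$|\Pi'(z-z_1)|\le6|\Pi(z-z_0)|+C\sqrt{(L+\operatorname{rank}\Pi')/\kappa}.$$

*Proof.* Let $Y=\Pi(z+\kappa^{-1/2}g)$, with $g$ an independent standard Gaussian vector. Given $Y=y$, the potential of $z$ is $V(z)+\kappa|\Pi z-y|^2/2$. Its Hessian is at least $(\kappa/6)I$.

The conditional mean $\bar z(y)$ has derivative $\kappa\operatorname{Cov}(z\mid Y=y)\Pi$, so it is $6$-Lipschitz. Set $z_1=\bar z(\Pi z_0)$. Then
$$|\Pi'(z-z_1)|\le|\Pi'(z-\bar z(Y))|+6|\Pi(z-z_0)|+6\kappa^{-1/2}|\Pi g|.$$
Apply the two standard facts to the first and last terms. ∎

**Proof of Proposition 4.** Call the desired stage $s_*$. Put
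$$L=K^{S-s_*}\in[r,m],\qquad R_*^2=L/\kappa_0=m/\kappa_{s_*}.$$
Call an event *likely* if it has probability at least $1-Ce^{-cL}$.

For $s=0,\dots,s_*$ we construct an estimator $\hat z_s$ of norm at most $m$ from the first $t_s$ outcomes. Set $\hat z_0=0$ and $\Pi_0=0$. For $s\ge1$, let $\Pi_s$ be the spectral projection of $A_s(\hat z_{s-1})^TA_s(\hat z_{s-1})$ onto eigenvalues below $\kappa_s$. By Lemma 6, its rank is less than $r$.

We prove by induction that, under every $P_j$ with $j\ge s+6$, it is likely that
$$|z-\hat z_s|^2\le Cm/\kappa_s,\qquad |\Pi_s(z-\hat z_s)|\le CR_*.\tag{12}$$
The case $s=0$ is Gaussian concentration.

For the inductive step, first work under $P_{s+6}$. Let
$$\Omega=B(0,m)\cap B(\hat z_{s-1},R_s)\cap B(\hat z_{s-2},R_{s-1}),$$
omitting the last ball when $s=1$. By induction it is likely that $z\in\Omega$, in which case $\Omega\subseteq B(z,2R_s)$. By Lemma 8 and the definition of $\Pi_j$, it is then likely that
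$$\nabla^2V+\kappa_j\Pi_j\succeq(\kappa_j/6)I\quad\text{on }\Omega,\qquad j=s-1,s.\tag{13}$$

Property (13) depends only on the transcript. If it fails, or if $\Omega$ has no interior, set $\hat z_s=0$. Otherwise apply Lemma 9 twice to the posterior conditioned on $\Omega$.

1. Take $(\kappa,\Pi,z_0)=(\kappa_{s-1},\Pi_{s-1},\hat z_{s-1})$ and $\Pi'=\Pi_s$. This gives an estimator $\tilde z$ for which $|\Pi_s(z-\tilde z)|\le CR_*$ is likely.
2. Take $(\kappa,\Pi,z_0)=(\kappa_s,\Pi_s,\tilde z)$, and call the resulting point $\hat z_s$. The choices $\Pi'=I$ and $\Pi'=\Pi_s$ give (12), because $R_*^2\le m/\kappa_s$.

It remains to pass from $P_{s+6}$ to $P_j$. Let $y$ be as in Lemma 7. Under each law, $y-z$ is independent of the transcript. So it is likely that $|y-z|^2\le Cm/\kappa_s$ and $|\Pi_s(y-z)|\le CR_*$. We may therefore replace $z$ by $y$ in (12), apply Lemma 7 to the failure event, and replace $y$ by $z$ again.

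The constants change at each of at most $S$ steps, so they depend only on $S$. Taking $s=s_*$ and $j=S$ proves the proposition. ∎

## 7. The hard target

### Hiding the label in a pure state

If $|z|\le m$, round $z$ to the nearest point $\zeta$ of $m^{-1}\mathbb Z^m$. Otherwise put $\zeta=0$. There are $e^{O(m\log m)}=2^{o(n)}$ possible labels. Define
$$\rho_\zeta=\mathbb E\big[\rho(w(z))\,1_{\{z\text{ rounds to }\zeta\}}\big],\qquad \pi_\zeta=\operatorname{tr}\rho_\zeta .$$

Draw independent circular complex Gaussian vectors $\phi_\zeta\in(\mathbb C^2)^{\otimes n}$ with covariance $\rho_\zeta$. For $|T|\le t_S$, Wick's formula and (5) give
$$\mathbb E\big\|\operatorname{tr}_{T^c}(\phi_\zeta\phi_{\zeta'}^*-1_{\zeta=\zeta'}\rho_\zeta)\big\|_F^2=\operatorname{tr}\big[(\operatorname{tr}_T\rho_\zeta)(\operatorname{tr}_T\rho_{\zeta'})\big]\le2^{-n+o(n)}.$$
Passing to the trace norm costs a factor $2^{|T|/2}=2^{o(n)}$, and there are $2^{o(n)}$ such sets $T$. So we can fix the vectors such that
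$$\sum_{|T|\le t_S}\ \sum_{\zeta,\zeta'}\big\|\operatorname{tr}_{T^c}(\phi_\zeta\phi_{\zeta'}^*-1_{\zeta=\zeta'}\rho_\zeta)\big\|_1\le2^{-n/3}.\tag{14}$$

The target $\psi$ is the normalization of $\sum_\zeta\phi_\zeta$. It does not depend on the strategy.

### Slowly varying phases

For $\tau\ge0$, multiply branch $\zeta$ by $\exp(i\sqrt{2\tau/m}\,g\cdot\zeta)$ and average over a standard Gaussian vector $g$. This gives the positive operator
$$\sum_{\zeta,\zeta'}H_\tau(\zeta,\zeta')\,\phi_\zeta\phi_{\zeta'}^*,\qquad H_\tau(\zeta,\zeta')=e^{-\tau|\zeta-\zeta'|^2/m}.$$
By (14) with $T=\varnothing$, its trace is $1+O(2^{-n/3})$. Let $\Theta_\tau$ be its normalization, so that $\Theta_0=|\psi\rangle\langle\psi|$.

For independent labels, $|\zeta-\zeta'|^2/m$ tends to $2$ in probability. So (14) gives, uniformly for $\tau\ge3$,
$$F(\Theta_\tau)=\sum_{\zeta,\zeta'}\pi_\zeta\pi_{\zeta'}H_\tau(\zeta,\zeta')+o(1)\le e^{-6}+o(1)<1/100.\tag{15}$$

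**Lemma 10.** Let $\mu_\pm$ be probability measures on $[0,\tau_*]$ with equal moments through degree $q$. Put $\rho_\pm=\int\Theta_\tau\,d\mu_\pm(\tau)$. For $1\le s\le S-36$,
$$d(\rho_+,\rho_-)\le C\sum_{j>q}\frac{(C\tau_*K^{1/2-s})^j}{j!}+C\exp(-cK^{S-s}).$$

*Proof.* Fix a strategy and stop it after $t_s$ steps. For a transcript $x$, let $\phi_{\zeta,x}$ be the unnormalized vector that $\phi_\zeta$ leaves on the unmeasured qubits. Put $H=\int H_\tau\,d(\mu_+-\mu_-)$. Whatever is measured afterwards, the total variation distance is at most
$$\sum_x\Big\|\sum_{\zeta,\zeta'}H(\zeta,\zeta')\,\phi_{\zeta,x}\phi_{\zeta',x}^*\Big\|_1+O(2^{-n/3}).\tag{16}$$

The effects of the transcripts that measure a given set $T$ sum to at most the identity. Hence (14) implies
$$\sum_{x,\zeta,\zeta'}\big|\langle\phi_{\zeta',x},\phi_{\zeta,x}\rangle-1_{\zeta=\zeta'}P(\zeta,x)\big|\le2^{-n/3}.\tag{17}$$

For a matrix $B$, let $\|B\|_{\rm fac}$ be the infimum of $\max|f|\cdot\max|f'|$ over Hilbert space factorizations $B(\zeta,\zeta')=\langle f'(\zeta'),f(\zeta)\rangle$. This is the usual factorization norm. It does not increase on submatrices, and tensoring factorizations shows that it is submultiplicative for entrywise products.

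Suppose each $B_x$ is supported on $U_x\times U'_x$ and has $\|B_x\|_{\rm fac}\le b$. The operator $\sum B_x(\zeta,\zeta')\phi_{\zeta,x}\phi_{\zeta',x}^*$ is a partial trace of the outer product of $\sum f(\zeta)\otimes\phi_{\zeta,x}$ and $\sum f'(\zeta)\otimes\phi_{\zeta,x}$. Cauchy–Schwarz and (17) therefore give
$$\sum_x\Big\|\sum_{\zeta,\zeta'}B_x(\zeta,\zeta')\phi_{\zeta,x}\phi_{\zeta',x}^*\Big\|_1\le b\,\big(P(\zeta\in U_x)+2^{-n/3}\big)^{1/2}\big(P(\zeta\in U'_x)+2^{-n/3}\big)^{1/2}.\tag{18}$$

Call $\zeta$ *good* for $x$ if $|\zeta-\hat z(x)|^2\le CmK^{1/2-s}$. By Proposition 4, the label is bad with probability at most $C\exp(-cK^{S-s})$. Split $H$ into four blocks according to whether the row and column labels are good.

Each $H_\tau$ is positive semidefinite with unit diagonal, so $\|H\|_{\rm fac}\le2$. By (18), the three blocks involving a bad label contribute at most $C\exp(-cK^{S-s})$ to (16).

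On the good block, write
$$\Delta(\zeta,\zeta')=\frac{|\zeta-\zeta'|^2}m=\frac{|\zeta-\hat z|^2+|\zeta'-\hat z|^2-2(\zeta-\hat z)\cdot(\zeta'-\hat z)}m .$$
This shows $\|\Delta\|_{\rm fac}\le CK^{1/2-s}$ on that block. Expand $H$ in entrywise powers of $\Delta$. The terms of degree at most $q$ cancel, and the coefficient in degree $j$ has modulus at most $\tau_*^j/j!$. Applying (18) finishes the proof. ∎

### Proof of Theorem 1

Write $n'$ for the number of qubits in the theorem. Choose $S$ with $\gamma(S+138)\ge213$. Choose $K$ so that $n=K^{S+138}$ satisfies $n\le n'\le2n$. Pad all states with $n'-n$ qubits in the state $|0\rangle$. This changes neither $F$ nor $d$.

**(a)** Apply Lemma 10 to the point masses at $0$ and $3$, with $q=0$ and $s=S-36$. It gives
$$d(\psi,\Theta_3)\le CK^{175}/n\le(n')^{-1+\gamma}.$$
The fidelity bound is (15).

**(b)** We use quadratically spaced nodes, as in Špalek's dual polynomial for OR [12]. Moment matching is also used, for different states and measurements, in [7].

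Let $b=7/\eta$ and $q\ge1$. Set $\tau_0=3$ and $\tau_j=3bj^2$ for $1\le j\le q$. Let $L_0,\dots,L_q$ be the Lagrange basis polynomials for these nodes. Then $L_0(0)>0$, and for $j\ge1$,
$$|L_j(0)|=\frac1{bj^2-1}\cdot\frac{2(q!)^2}{(q-j)!\,(q+j)!}\le\frac4{bj^2}.$$
So $\sum_{j\ge1}|L_j(0)|\le\eta$.

Consider the signed measure with mass $1$ at $0$ and mass $-L_j(0)$ at each $\tau_j$. It annihilates polynomials of degree at most $q$. Normalize its positive and negative parts to probability measures $\mu_+$ and $\mu_-$. They have equal moments through degree $q$, and we may take $\tau_*=21q^2/\eta$.

We have $\mu_+(\{0\})\ge1/(1+\eta)$, so $F(\rho_+)\ge1-\eta$. The measure $\mu_-$ is supported in $[3,\infty)$, so $F(\rho_-)\le1/100$ by (15).

Put $X=\sqrt{\eta m}$. The choice of $S$ gives
$$X\ge K^{37}\sqrt{\eta\,(n')^{1-\gamma}}\ge K^{37}.$$
Take $q=\lfloor X/K\rfloor$, and choose $s$ with $X/K<K^{S-s}\le X$. Then $1\le s\le S-36$ and $\eta K^s\ge X$. Consequently
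$$C\tau_*K^{1/2-s}\le CqK^{-1/2}\le q/10 .$$
For large $K$, Lemma 10 now gives
$$d(\rho_+,\rho_-)\le Ce^{-q}+Ce^{-cX/K}\le\exp\Big(-\sqrt{\eta\,(n')^{1-\gamma}}\Big).\qquad∎$$
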